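\documentclass{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nrem}[thm]{Notational Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ii}{\mathrm i}
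\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}

\title{Tracy--Widom limit for free sums and matrix pencils\\ from polylogarithmically many random bits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that edge universality for $A+UBU^*$ survives an exponential reduction in the randomness of $U$. We give a distribution on the unitary or orthogonal group of degree $N=2^n$ that is sampled with $\mathrm{poly}(n)$ random bits and supported on circuits with $\mathrm{poly}(n)$ gates. It does not depend on $A$ or $B$. Under this distribution the eigenvalues at a regular edge converge to the Airy point process, with the deterministic centering and scaling given by free probability. The same distribution works for sums of any fixed number of rotated matrices and, more generally, at every regular edge of a Hermitian linear pencil in several independent copies of $U$. The proof is a renormalization along a chain of subgroups, which reduces the edge statistics to moments of polylogarithmic order.
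\end{abstract}

{\footnotesize\textit{AMS Subject Classification (2020)}: 60B20, 46L54, 68Q87}

\section{Introduction}

Let $A$ and $B$ be deterministic $N\times N$ Hermitian matrices, and consider
\begin{equation}\label{eq:model}
H=A+UBU^*.
\end{equation}
For Haar-distributed unitary or orthogonal $U$, Ji and Park \cite{JP} proved that the largest eigenvalue of $H$ has Tracy--Widom fluctuations of size $N^{-2/3}$ around the edge of the free convolution. They assume that the spectra of $A$ and $B$ approach laws with power behavior at the upper edge.

A Haar matrix has order $N^2$ independent parameters. Random matrix statistics are expected far beyond this setting, for instance in systems of $n$ qubits, where $N=2^n$ but there are only $\mathrm{poly}(n)$ parameters. We prove that such a small amount of randomness can replace Haar measure at the edge. We introduce random matrices called \emph{cascades}, which can be sampled with $O(\log^{14}N)$ bits. Theorem \ref{thm:main} states that, for matrices $U_1,\dots,U_d$ built from cascades, every Hermitian linear pencil in $U_1,\dots,U_d$ has Airy statistics at its regular edges. The coefficients of the pencil may be large deterministic matrices with arbitrary eigenvectors. Examples are \eqref{eq:model} and
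\[
B_0+U_1B_1U_1^*+\dots+U_dB_dU_d^*,\qquad U_1+U_1^*+\dots+U_d+U_d^*.
\]
By linearization, the theorem applies to any self-adjoint polynomial whose pencil has a regular edge. Haar matrices are themselves cascades, so the theorem of \cite{JP} is a special case. We do not use it in the proof.

The usual substitute for Haar measure is a $t$-design, a distribution that reproduces the Haar moments up to order $t$. However, polynomials of degree $t$ resolve the edge only on the scale $t^{-2}$. A direct moment argument therefore needs $t\gg N^{1/3}$, and hence a power of $N$ random bits. A cascade is instead a product of designs of order $\log^{12}N$, acting on nested subspaces of dimensions $N,N/2,N/4,\dots$. Each factor is used to cross one spectral scale. The proof has three parts:
\begin{itemize}
\item[(i)] A determinant identity of Ihara--Bass type expresses the effect of one factor through $\det(1-X\cV Y\cV^*)$, with centered matrices $X$ and $Y$.
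\item[(ii)] When the active dimension shrinks by a constant factor, the spectral radius of $X\cV Y\cV^*$ stays below one by a constant. Moments of low order then show that the subordination equation is reproduced at the next scale, with summable errors.
\item[(iii)] At active dimension $N^{2/3}\log^8N$, the edge statistics are determined by traces of words of polylogarithmic length. Their moments are sums over trivalent ribbon graphs with universal weights.
\end{itemize}

\subsection{Related works}
For Haar-distributed $U$, rigidity at the edge of \eqref{eq:model} is due to Bao, Erd\H{o}s and Schnelli \cite{BES}, and bulk universality to Che and Landon \cite{CL}. Ahn \cite{Ahn} obtained Airy statistics for a class of unitarily invariant sums. For polynomials in Haar matrices, convergence of the norm and quantitative versions of it are proved in \cite{CMale,BC,CGV}. We know of no earlier edge universality theorem in the generality of Theorem \ref{thm:main}, even under Haar measure. Recent universality results for related models include the edge of random regular graphs \cite{HMY} and the bulk of polynomials in Wigner matrices \cite{GHW}. The latter rests on the loop equation characterization of \cite{BH}. All these models use at least order $N$ random bits.

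Spectral results with little randomness include the semicircle law for pseudo-Wigner matrices \cite{SXT}, explicit near-Ramanujan graphs \cite{MOP}, quantum expanders from designs \cite{La}, and derandomized matrix concentration \cite{WLZ}. They concern the global law or the norm to leading order, and not fluctuations on the scale $N^{-2/3}$.

Several ingredients of our proof have earlier sources. Cascades imitate the subgroup algorithm of Diaconis and Shahshahani \cite{DS}. Spending a fresh pseudorandom object on each of a sequence of shrinking subproblems goes back to Ajtai and Wigderson \cite{AW}, and Kothari and Meka \cite{KM} did so with orthogonal designs to fool spherical caps. The centering in (i) is that of Haagerup \cite{Ha} and Lehner \cite{Le}, and is related to the non-backtracking operators of \cite{BC}. Part (iii) follows the moment method of Soshnikov \cite{So}, in the form given by Feldheim and Sodin \cite{FS}. We encode Weingarten sums by surfaces as in \cite{MP}.

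\subsection{Organization}
Section \ref{sec:main} contains the definitions and results, and Section \ref{sec:prelim} the deterministic preliminaries. In Section \ref{sec:proof} we deduce the main theorem from three propositions. Section \ref{sec:wg} gives the moment estimates for designs. The propositions are proved in Sections \ref{sec:rg} and \ref{sec:last}. Appendix \ref{sec:sum} verifies our assumption for free sums. The unitary and orthogonal cases are treated together.

\begin{nrem}
We put $L=\log N$. We write $\Tr$ and $\tr$ for the trace and the normalized trace, $\|\cdot\|$ and $\|\cdot\|_{\HS}$ for the operator and Hilbert--Schmidt norms, and $\spr$ for the spectral radius. The letters $c,C,K$ denote positive constants that are independent of $N$ and may change from line to line. We always take $N$ large.
\end{nrem}

\section{Definitions and main result}\label{sec:main}

Let $\mathbb G(m)$ be the orthogonal group of degree $m$ if $\beta=1$, and the unitary group if $\beta=2$.

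\begin{defn}\label{def:cascade}
Let $n_*=\lceil L^{12}\rceil$. A random $V\in\mathbb G(m)$ is a \emph{design} if
\[
\big\|\E[V^{\otimes l}\otimes\overline V^{\otimes l'}]-\E_{\mathrm{Haar}}[V^{\otimes l}\otimes\overline V^{\otimes l'}]\big\|\le N^{-4n_*},\qquad 0\le l,l'\le n_*.
\]
A \emph{cascade} is a product
\[
W=V^{(0)}(V^{(1)}\oplus I)\cdots(V^{(k_*)}\oplus I)\in\mathbb G(N),\qquad k_*=\lfloor\tfrac12\log_2N\rfloor,
\]
where $V^{(k)}\in\mathbb G(\lfloor2^{-k}N\rfloor)$ are independent designs.
\end{defn}

Fix integers $d$ and $q_1,\dots,q_d\geq1$. We use the labels $\iota\in\{1,1',\dots,d,d'\}$, with $(i')'=i$ and $q_{i'}=q_i$. Let $q=\sum_\iota q_\iota$, and let $\cB=\bigoplus_\iota M_{q_\iota}(\C)\subset M_q(\C)$. We equip $\cB$ with the bilinear form $\langle y,y'\rangle=\Tr yy'$ and the Hilbert--Schmidt norm $|\cdot|$. Let $\sigma\in M_q(\C)$ be the permutation matrix that exchanges the blocks $i$ and $i'$ for all $i$. Elements of $M_q(\C)$ act on $\C^q\otimes\C^m$ through the first factor. For a matrix $X$ on this space, $\tau X\in\cB$ denotes the block diagonal part of $(\mathrm{id}\otimes\tr)X$.

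\begin{defn}\label{def:pencil}
Let $W_\iota$ be $2d$ independent cascades, and put
\[
U_i=W_iW_{i'}^*,\qquad \cW=\bigoplus_\iota I_{q_\iota}\otimes W_\iota,\qquad\text{so that}\quad
\cW\sigma\cW^*=\bigoplus_{i=1}^d\begin{pmatrix}0&I_{q_i}\otimes U_i\\ I_{q_i}\otimes U_i^*&0\end{pmatrix}.
\]
A \emph{pencil} is a matrix
\[
\cL(z)=zP-Q-R\,\cW\sigma\cW^*R^*,
\]
where $P\ge0$, $Q=Q^*$ and $R$ are deterministic, and real if $\beta=1$. Its \emph{eigenvalues} are the zeros of $\det\cL$, with multiplicity. Since $P\geq0$, they are real unless $\det\cL\equiv0$.
\end{defn}

Every self-adjoint polynomial $H$ in the $U_i$, the $U_i^*$ and deterministic matrices has a pencil with $\det\cL(z)$ proportional to $\det(z-H)$; see \cite{An}. For $z\in\C$ and $\omega\in\cB$ we define, whenever the inverses exist,
\begin{equation}\label{eq:dyson}
\begin{gathered}
M=zP-Q-R\omega R^*,\qquad G=R^*M^{-1}R,\qquad g=\tau G,\qquad X=G-g,\\
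u=\omega+g^{-1},\qquad v=g-h(u),\qquad\text{where }h(u)=\tau(u-\sigma)^{-1}.
\end{gathered}
\end{equation}
The equation $v=0$ is the subordination equation for the pencil in which the $U_i$ are replaced by free Haar unitaries. We assume that it has a nondegenerate square root singularity at a point $E$. A star marks values at $(E,\omega_*)$.

\begin{assump}[Regular edge]\label{ass:reg}
The size of $\cL$ is at most $C_0N$, and $\|P\|,\|Q\|,\|R\|\le C_0$. There are $E\in[-C_0,C_0]$ and Hermitian $\omega_*,e\in\cB$, real if $\beta=1$, with the following properties.
\begin{itemize}
\item[(i)] We have $v_*=0$, and $\omega_*$, $M_*^{-1}$, $g_*^{-1}$, $(u_*-\sigma)^{-1}$ have norm at most $C_0$.
\item[(ii)] Let $Y_*=g_*^{-1}(u_*-\sigma)^{-1}g_*^{-1}-g_*^{-1}$. Define operators on $\cB$ by $\sT y=\tau(X_*yX_*)$ and $\sS y=\tau(Y_*yY_*)$, and put $f=\sT e$. Then
\[
\sS f=e,\qquad\langle e,f\rangle=1,\qquad e,f\ge C_0^{-1},
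\]
and $1-\sS\sT$ has an inverse of norm at most $C_0$ on its invariant subspace $\cB_0=\{y:\langle f,y\rangle=0\}$.
\item[(iii)] The following two numbers are at least $C_0^{-1}$:
\[
a=\frac1N\Tr\big(PM_*^{-1}ReR^*M_*^{-1}\big),\qquad b=-\frac12\big\langle g_*^{-1}fg_*^{-1},\partial_\omega^2v[e,e]\big\rangle\Big|_{(E,\omega_*)}.
\]
\end{itemize}
We put $\gamma=ab^{-1/3}$. The edge is called \emph{definite} if also $M_*>0$ and $u_*-\sigma>0$.
\end{assump}

All data may depend on $N$, except $d$, the $q_i$ and $C_0$. Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_\beta$ point process, the edge limit of the GOE or GUE. Then $\mathfrak a_1$ has the Tracy--Widom law $F_\beta$.

\begin{thm}\label{thm:main}
Under Assumption \ref{ass:reg} there is $c>0$ such that, with probability tending to one, $\cL$ has no eigenvalue in $[E+N^{-2/3}L^5,E+c]$. If $\lambda_1\ge\lambda_2\ge\cdots$ are its eigenvalues below $E+c$, then for every fixed $k$,
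\[
\big(\gamma N^{2/3}(\lambda_i-E)\big)_{1\le i\le k}\longrightarrow(\mathfrak a_i)_{1\le i\le k}\qquad\text{in distribution.}
\]
If the edge is definite, then with probability tending to one $\lambda_1$ is the largest eigenvalue of $\cL$.
\end{thm}

For free sums the assumption reduces to a scalar condition.

\begin{cor}\label{cor:sum}
Let $B_0,\dots,B_d$ be Hermitian $N\times N$ matrices, real if $\beta=1$, with $\|B_i\|\le C_0$ and $\tr B_i^2-(\tr B_i)^2\ge C_0^{-1}$. For $y>0$, let $w_i(y)>\lambda_{\max}(B_i)$ solve $\tr(w_i-B_i)^{-1}=y$, and put
\[
\mathsf z(y)=\sum_{i=0}^dw_i(y)-\frac dy.
\]
Suppose that $\mathsf z'(y_*)=0$ at a point $y_*\ge C_0^{-1}$ where $w_i(y_*)\ge\lambda_{\max}(B_i)+C_0^{-1}$ for all $i$. Then the largest eigenvalues of $B_0+\sum_{i=1}^dU_iB_iU_i^*$ converge as in Theorem \ref{thm:main}, with
\[
E=\mathsf z(y_*),\qquad\gamma=(2/\mathsf z''(y_*))^{1/3}.
\]
\end{cor}

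The hypotheses of \cite{JP} imply those of Corollary \ref{cor:sum}, and $E$ is then within $N^{-1+o(1)}$ of the limiting edge. Assumption \ref{ass:reg} also holds for $\sum_i(U_i+U_i^*)$ when $d\ge2$, with a definite edge at $E=2\sqrt{2d-1}$. These facts and the corollary are proved in Appendix \ref{sec:sum}.

\begin{rem}[Sampling]
O'Donnell, Servedio and Paredes \cite[Theorem 1.1]{OSP} construct distributions on $\mathbb G(2^n)$ that reproduce $\E_{\mathrm{Haar}}[V^{\otimes t}\otimes\overline V^{\otimes t}]$ with error $\epsilon$. They use $O(nt+\log\epsilon^{-1})$ random bits and output explicit circuits with $\mathrm{poly}(nt)\log\epsilon^{-1}$ gates. Lower orders $l=l'$ occur as subrepresentations. To cover $l\ne l'$, multiply by an independent uniform $2^j$-th root of unity with $2^j>t$, or by a random sign if $\beta=1$. So for $N=2^n$ there is an explicit cascade that uses $O(n^{14})$ random bits. It is a product of $\mathrm{poly}(n)$ controlled one- and two-qubit gates.
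\end{rem}

\begin{rem}[Sharpness]
At least $\log_2N-2$ random bits are necessary. Suppose that $U$ takes at most $N/4$ values. Let $B$ be a projection of rank $N/4$ with $B\psi=\psi\ne0$. Let $A$ be a projection of the same rank whose range contains all the vectors $U\psi$. Then $A+UBU^*$ always has the eigenvalue $2$, whereas the hypotheses of Corollary \ref{cor:sum} hold with $E=1+\sqrt3/2$. We have not optimized the exponent $14$.
\end{rem}

\begin{rem}
The nested structure of a cascade is essential to our argument. We make no claim about a single design of polylogarithmic order, or about ordinary local random circuits.
\end{rem}

\section{Preliminaries}\label{sec:prelim}

We begin with the determinant identity.

\begin{lem}\label{lem:ihara}
Let $M,g,X,u$ be as in \eqref{eq:dyson}, with $G$ acting on $\C^q\otimes\C^m$. Let $\Sigma$ be a matrix on this space with $u-\Sigma$ invertible, and let $\cV$ be a unitary that commutes with $\cB$. Put
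\[
Y=g^{-1}(u-\Sigma)^{-1}g^{-1}-g^{-1},\qquad Z=X\cV Y\cV^*,\qquad M'=zP-Q-R\cV\Sigma\cV^*R^*.
\]
Then
\begin{equation}\label{eq:ihara}
\det M'=\det M\,(\det g)^m\det(u-\Sigma)\det(1-Z).
\end{equation}
If $M$, $g$ and $u-\Sigma$ are positive definite and $\spr Z<1$, then $M'>0$.
\end{lem}

\begin{proof}
We may absorb $\cV$ into $\Sigma$. From $1+gY=(u-\Sigma)^{-1}g^{-1}$ and $\Sigma-\omega=g^{-1}-(u-\Sigma)$ we get $(\Sigma-\omega)(1+gY)=Y$. Hence
\[
(1-G(\Sigma-\omega))(1+gY)=1-XY.
\]
This proves \eqref{eq:ihara}, since $\det M'=\det M\det(1-G(\Sigma-\omega))$.

In the positive case, $(1+tgY)g=(1-t)g+t(u-\Sigma)^{-1}>0$ for $0\le t\le1$. The Hermitian matrices $M-R\,tY(1+tgY)^{-1}R^*$ join $M$ to $M'$. By the same computation, their determinants are nonzero multiples of $\det(1-tZ)\ne0$.
\end{proof}

Next we choose coordinates near the edge. For any $P,Q,R$ and fixed $z$, differentiating \eqref{eq:dyson} gives
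\begin{equation}\label{eq:du}
\dd g=g\,\dd\omega\,g+\tau(X\,\dd\omega\,X),\qquad g\,\dd u\,g=-\tau(X\,\dd\omega\,X).
\end{equation}
Since $v_*=0$, we have $\tau Y_*=0$, and therefore $h'(u_*)[g_*^{-1}yg_*^{-1}]=-y-g_*(\sS y)g_*$. It follows that, at $(E,\omega_*)$,
\begin{equation}\label{eq:dv}
g_*^{-1}\partial_\omega v[y]g_*^{-1}=y-\sS\sT y,\qquad g_*^{-1}(\partial_zv)g_*^{-1}=-\sS\partial_zg.
\end{equation}
The operators $\sS$ and $\sT$ are symmetric for $\langle\cdot,\cdot\rangle$. In particular $-\langle f,\sS\partial_zg\rangle=-\langle e,\partial_zg\rangle=a$.

Let $x=\langle f,\omega-\omega_*\rangle$, and let $\eta$ be the $\cB_0$-component of $g_*^{-1}vg_*^{-1}$ in $\cB=\C e\oplus\cB_0$. By \eqref{eq:dv} and the inverse function theorem, $p=(x,\eta,z)$ are analytic coordinates on a neighborhood of $p_*=(0,0,E)$ of fixed size. We write
\[
|p|=\max(|x|,|\eta|^{1/2},|z-E|^{1/2}),\qquad\cP(\varrho)=\{p:|p|<\varrho\},\qquad p^\dagger=(\bar x,\eta^*,\bar z),
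\]
and call $p$ real if $p=p^\dagger$. We denote the functions \eqref{eq:dyson} in these coordinates by $\omega_0,u_0,v_0$, and so on. By \eqref{eq:du}, \eqref{eq:dv} and the definition of $b$,
\begin{equation}\label{eq:exp0}
\begin{gathered}
\omega_0=\omega_*+xe+O(|p|^2),\qquad u_0=u_*-xg_*^{-1}fg_*^{-1}+O(|p|^2),\\
g_*^{-1}v_0g_*^{-1}=\eta+\big(a(z-E)-bx^2\big)e+O(|p|^3).
\end{gathered}
\end{equation}
Put $\Omega(u,v)=u-(h(u)+v)^{-1}$, so that $\omega=\Omega(u,v)$ in \eqref{eq:dyson}. We have $\partial_v\Omega(u_*,0)[y]=g_*^{-1}yg_*^{-1}$. Hence, uniformly for $0<s\le1$ and $|p|\le cs$,
\begin{equation}\label{eq:exps}
\Omega(u_0,v_0/s)=\omega_*+xe+\frac{\eta+(a(z-E)-bx^2)e}s+O(|p|^2).
\end{equation}
By \eqref{eq:exp0}, the set $\{v_0=0\}$ is an analytic curve $p(\xi)=(x(\xi),0,z(\xi))$, $|\xi|\le cN^{1/3}$, where
\begin{equation}\label{eq:curve}
z(\xi)=E+\frac{\xi^2}{\gamma N^{2/3}},\qquad x(\xi)=-\frac{\xi}{(Nb)^{1/3}}\big(1+O(|\xi|N^{-1/3})\big).
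\end{equation}

Finally we introduce the norm that will control spectral radii. For $X$ on $\C^q\otimes\C^m$, let
\[
\|X\|_2=m^{-1/2}\|X\|_{\HS},\qquad\rho(X)=\sup\|yXy'\|_2,
\]
where $y,y'\in\cB$ have Schatten $4$-norm one. The norm $\rho$ is equivalent to $\|\cdot\|_2$, and it is invariant under adjoints and transposes. Factor $y$ and $y'$ by polar decomposition and apply the Cauchy--Schwarz inequality. This gives the first of the bounds
\begin{equation}\label{eq:rho}
|m^{-1}\Tr(XyX'y')|\le\rho(X)\rho(X')|y||y'|,\qquad\rho(X)^2\le\|y\mapsto\tau(XyX^*)\|,
\end{equation}
and the second is immediate from the definition.

Let $\kappa\in\cB$ be the positive definite solution of $\kappa^2f\kappa^2=e$. For all matrices called $X$ or $Y$, we write
\[
\wh X=\kappa X\kappa,\qquad\wh Y=\kappa^{-1}Y\kappa^{-1},\qquad\text{and we put}\quad\hat e=\kappa^{-1}e\kappa^{-1}=\kappa f\kappa.
\]
Then $|\hat e|=1$, and the hats change $Z$ only by a similarity. The maps $y\mapsto\tau(\wh X_*y\wh X_*)$ and $y\mapsto\tau(\wh Y_*y\wh Y_*)$ preserve positivity and fix $\hat e>0$, so their powers are bounded. They are also self-adjoint, and thus have norm one. Hence
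\begin{equation}\label{eq:rho1}
\rho(\wh X_*)\le1,\qquad\rho(\wh Y_*)\le1.
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first fix a small constant $\delta>0$, and then a much smaller constant $\theta$, which is a negative power of two. When the order of these choices matters, $c$ and $C$ do not depend on $\delta$ or $\theta$, and $K$ may depend on $\delta$ but not on $\theta$. Put
\[
m_j=\lfloor\theta^jN\rfloor,\qquad s_j=\frac{m_j}N,\qquad\theta_j=\frac{m_{j+1}}{m_j},\qquad\eps_j=\frac{L^2}{Ns_j^3}.
\]
Let $J$ be the largest index with $s_J\ge N^{-1/3}L^8$, and define
\[
\Lambda=b^{-2/3}N^{1/3}s_J.
\]
Then $J=O(L)$, $\Lambda$ is of order $L^8$, and $\eps_j\le L^{-22}$ for $j\le J$.

A \emph{block design} is a matrix $\bigoplus_\iota I_{q_\iota}\otimes V_\iota$ with independent designs $V_\iota$. A design multiplied by an independent element of the same group is again a design. Grouping the factors of the cascades, we can therefore write
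\[
\cW_0=\cW,\qquad\cW_j=\cV_j(\cW_{j+1}\oplus I).
\]
Here $\cV_j$ and $\cW_j$ are block designs on $\C^q\otimes\C^{m_j}$, and both are independent of $\mathcal F_j$, the $\sigma$-algebra generated by $\cV_0,\dots,\cV_{j-1}$. Let $\Pi_j$ project $\C^{m_j}$ onto its first $m_{j+1}$ coordinates. Starting from $Q_0=Q$ and $R_0=R$, put
\[
Q_{j+1}=Q_j+R_j\cV_j\big(\sigma\otimes(1-\Pi_j)\big)\cV_j^*R_j^*,\qquad R_{j+1}=R_j\cV_j\big|_{\C^q\otimes\C^{m_{j+1}}}.
\]
Then $\cL(z)=zP-Q_j-R_j\cW_j\sigma\cW_j^*R_j^*$ for every $j$. Given $\mathcal F_j$, this is a pencil of the original form, with $m_j$ in place of $N$.

We define functions $\omega_j(p)$ recursively by
\begin{equation}\label{eq:rec}
\omega_{j+1}=\Omega(u_j,v_j/\theta_j).
\end{equation}
Here $M_j,G_j,g_j,X_j,u_j,v_j$ denote the functions \eqref{eq:dyson} for $(P,Q_j,R_j)$, evaluated at $(z,\omega_j(p))$. Let $\Xi_j\in\mathcal F_j$ be the event that the following statements hold for all $i\le j$.
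\begin{itemize}
\item[(a)] The function $\omega_i$ is analytic on $\cP(\delta s_i)$. On this domain $M_i$ and $g_i$ are invertible, and
\begin{equation}\label{eq:ind}
|u_i-u_0|+|v_i-v_0/s_i|\le\eps_is_i.
\end{equation}
\item[(b)] On the same domain, $|F_i-F_0|\le iL^2$ for an analytic branch of
\[
F_i=\log\det M_i+m_i\log\det\big(g_i(u_i-\sigma)\big).
\]
The second determinant is taken in $M_q(\C)$.
\item[(c)] If the edge is definite, then $M_i>0$ at the real points of this domain.
\end{itemize}
All the formulas commute with adjoints, so $X_j(p)^*=X_j(p^\dagger)$. For $\beta=1$ they also commute with transposes, so $X_j,g_j,u_j$ are complex symmetric matrices when $\eta=0$.

\begin{prop}\label{prop:rg}
We have $\mathbb P(\Xi_J)=1-O(1/L)$.
\end{prop}

On $\Xi_j$, and along the curve \eqref{eq:curve}, define
\[
Y_j=g_j^{-1}(u_j-\sigma)^{-1}g_j^{-1}-g_j^{-1},\qquad Z_j(\xi)=X_j\cW_jY_j\cW_j^*.
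\]
Lemma \ref{lem:ihara} with $\Sigma=\sigma$ gives
\begin{equation}\label{eq:zeta}
\det\cL(z(\xi))=\ee^{F_j(p(\xi))}\det(1-Z_j(\xi)).
\end{equation}
Let $\Gamma$ be the segment from $L^2-2\ii L^2$ to $L^2+2\ii L^2$. For $t>0$, define on $\Xi_J$
\begin{equation}\label{eq:St}
S_t=\frac1{2\sqrt\pi\,t^{3/2}}-\sum_{1\le r\le\Lambda L^3}\frac1{2\pi\ii r}\int_\Gamma\ee^{t\xi^2}\,\partial_\xi\Tr Z_J(\xi)^r\,\dd\xi.
\end{equation}

\begin{prop}\label{prop:trace}
There is $c>0$ such that the following holds with probability $1-o(1)$. The pencil has no eigenvalue in $[z(L^2),E+c]$, and none above $E+c$ if the edge is definite. Moreover, with $\hat\lambda_i=\gamma N^{2/3}(\lambda_i-E)$, we have for each fixed $t>0$
\[
\sum_i\ee^{t\hat\lambda_i}=S_t+o(1).
\]
\end{prop}

\begin{prop}\label{prop:mom}
For fixed $t_1,\dots,t_k>0$ we have, uniformly on $\Xi_J$,
\[
\E[S_{t_1}\cdots S_{t_k}\mid\mathcal F_J]\longrightarrow\mathfrak m_\beta(t_1,\dots,t_k).
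\]
The limit is finite and depends only on $\beta$ and $t_1,\dots,t_k$.
\end{prop}

All the estimates are uniform over the pencils that satisfy Assumption \ref{ass:reg} with a given $C_0$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:trace}, only the convergence in distribution remains to be proved. By the three propositions, $\sum_i\ee^{t\hat\lambda_i}$ is tight for every $t>0$. So the point processes $\sum_i\delta_{\hat\lambda_i}$ are tight, and no point escapes to $+\infty$. Let $(\mathfrak b_i)$ be a subsequential limit. Tightness at $t/2$ and at $2t$ controls the two tails of the sum. Hence $\sum_i\ee^{t\hat\lambda_i}$ converges in law to $\sum_i\ee^{t\mathfrak b_i}$, jointly for finitely many $t$. The variables $S_t$ are real, and on $\Xi_J$ their products are uniformly integrable by Proposition \ref{prop:mom}. Thus
\begin{equation}\label{eq:laplace}
\E\prod_{l=1}^k\sum_i\ee^{t_l\mathfrak b_i}=\mathfrak m_\beta(t_1,\dots,t_k).
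\end{equation}

To identify $\mathfrak m_\beta$, take $U$ Haar distributed, and let $\sqrt2A$ and $\sqrt2B$ be independent GOE or GUE matrices. By rigidity \cite{EYY}, with probability $1-o(1)$ the matrices $A$ and $B$ have no outliers, and their spectral measures are within $N^{-1+\epsilon}$ of a semicircle law. Conditionally on such $A$ and $B$, Appendix \ref{sec:sum} gives a definite regular edge with $E=2+O(N^{-1+\epsilon})$ and $\gamma=1+o(1)$. On the other hand, $A+UBU^*$ is a GOE or GUE matrix. So \eqref{eq:laplace} holds for the Airy$_\beta$ process.

By uniqueness of Laplace transforms, every subsequential limit has the same moment measures as the Airy$_\beta$ process. These determine the law, because the number of Airy$_\beta$ points in a half-line $(x,\infty)$ has exponential moments. For $\beta=2$ this holds since the process is determinantal. For $\beta=1$ that number is stochastically at most one plus twice the number for $\beta=2$, by the decimation identity of \cite{FR}. The convergence of the top $k$ points follows.
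\end{proof}

\section{Moment estimates for designs}\label{sec:wg}

In this section $\cV$ is a block design on $\C^q\otimes\C^m$, with $\sqrt N\le m\le N$. We fix $K$, and call a deterministic matrix $X$ on this space an \emph{admissible letter} if
\begin{equation}\label{eq:adm}
\rho(X)\le1,\qquad\|X\|\le K\sqrt m\,\Lambda^{-3/2},\qquad|\tau X|\le K(m\Lambda)^{-1/2}.
\end{equation}
For fixed $k$, we consider
\begin{equation}\label{eq:words}
\E\prod_{i=1}^k\Tr\Big(\prod_{l=1}^{r_i}X_{il}\cV Y_{il}\cV^*\Big),\qquad n:=r_1+\dots+r_k\le n_*,
\end{equation}
where all the letters $X_{il},Y_{il}$ are admissible. In this section $C$ may depend on $k$ and $K$.

The absolute values of the entries of a letter sum to at most $Cm^{3/2}$. So replacing the designs by Haar matrices changes \eqref{eq:words} by at most $C^nm^{3n}N^{-4n_*}\le N^{-n_*/2}$. This error is negligible in every use below.

For Haar matrices, the Weingarten formula expands \eqref{eq:words} as a sum over \emph{diagrams} $\mathfrak d=(\pi,\pi')$. These are pairs of perfect matchings of the $2n$ occurrences of $\cV$ and $\cV^*$. The matching $\pi$ identifies row indices of the $V_\iota$, and $\pi'$ identifies column indices. For $\beta=2$, each pair joins a $\cV$ to a $\cV^*$. Every occurrence carries an index in $\{1,\dots,q\}$, which is summed over, and matched occurrences must have indices with the same label $\iota$. By the uniform estimates of Collins and Matsumoto \cite[Theorem 3.2 and Section 4]{CM}, the product of the Weingarten functions of all the labels is
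\begin{equation}\label{eq:wg}
\big(1+O(n^{7/2}/m)\big)\,m^{-n}\prod(-m)^{1-l}\mathrm{Cat}_{l-1}.
\end{equation}
The product runs over the cycles of $\pi\cup\pi'$, and $2l$ is the length of the cycle. We write $w(\mathfrak d)$ for the total contribution of $\mathfrak d$.

We view a diagram as a ribbon graph, possibly nonorientable. Take $k$ polygons. The $i$-th has $4r_i$ sides: a row side and a column side for each occurrence in the $i$-th trace. Its corners are marked cyclically $X,W,Y,W$, where $X$ and $Y$ are the letters and $W$ separates the two sides of an occurrence. Glue the sides according to $\pi$ and $\pi'$, respecting the marks. The graph obtained has $k$ faces and $2n$ edges. Each edge carries two indices with the same label, that is, a basis element of $\cB$. Apart from the first factor in \eqref{eq:wg}, $w(\mathfrak d)$ is the contraction along the edges of the following multilinear forms on $\cB$:
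\begin{equation}\label{eq:vertices}
\begin{aligned}
&m^{-D/2}\Tr(X_1y_1\cdots X_Dy_D)&&\text{at an $X$-vertex of degree $D$, and likewise at a $Y$-vertex},\\
&(-m)^{1-l}\mathrm{Cat}_{l-1}\Tr(y_1\cdots y_{2l})&&\text{at a $W$-vertex of degree $2l$}.
\end{aligned}
\end{equation}
Here $X_1,\dots,X_D$ are the letters at the corners of the vertex. For $\beta=1$, some letters and some arguments may be transposed.

Erasing the vertices of degree two gives the \emph{skeleton} of the diagram. Its components that have no vertex left are called \emph{bare cycles}. Let $\nu$ be the number of edges of the skeleton, not counting bare cycles, and let $\nu_0$ be the number of bare cycles. We call the corresponding $\nu+\nu_0$ paths and cycles of the diagram its \emph{strips}. Let $\mu$ be the sum of $(D-3)_+$ over the vertices.

\begin{lem}\label{lem:count}
We have $|w(\mathfrak d)|\le C^{\nu+1}\Lambda^{-\nu-\mu}$. At most $C^{\nu+1}n^{k-\nu_0}$ diagrams have a given skeleton and given strip lengths. Moreover, for each $n\le n_*$ and $\nu\ge0$,
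\begin{equation}\label{eq:count}
\sum_{r_1+\dots+r_k=n}\ \sum_{\mathfrak d:\,\nu(\mathfrak d)=\nu}C^{\nu+1}\Lambda^{-\nu-\mu(\mathfrak d)}\le C'^{\,\nu+1}n^{k-1}(n/\Lambda)^\nu\nu^{-2\nu/3},
\end{equation}
for a constant $C'$. The sum of the right side over $\nu$ is at most $Cn^{k-1}\exp(C(n/\Lambda)^{3/2})$.
\end{lem}

\begin{proof}
By \eqref{eq:rho}, every vertex of degree two is a bilinear form of norm at most one, and so every strip is a contraction on $\cB$. At any other vertex, the coefficients of \eqref{eq:vertices} are at most $C^D\Lambda^{-D/2-(D-3)_+}$. For $D=1$ this is the last bound in \eqref{eq:adm}. For $D\ge3$, estimate two letters in Hilbert--Schmidt norm and the others in operator norm, which gives $C^D\Lambda^{-3(D-2)/2}$. For $W$-vertices use $m\ge\Lambda^3$. Since the degrees in the skeleton sum to $2\nu$, the contraction is at most $C^{\nu+1}\Lambda^{-\nu-\mu}$.

The first factor in \eqref{eq:wg} depends on the labels only through two pieces of data: the labels of the $W$-vertices of degree above two, and the number of $W$-vertices of degree two with each label. We can fix these numbers by Fourier inversion, inserting a central unitary element of $\cB$ at each $W$-vertex of degree two. The insertions preserve all the bounds above. So this factor changes $w(\mathfrak d)$ by at most $n^{C}m^{-1}C^{\nu+1}\Lambda^{-\nu-\mu}$. This proves the first claim.

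Given the skeleton and the strip lengths, a diagram is determined by the marks at the start of each strip, the numbering of the faces, and a starting corner and direction in each face. A bare cycle has a rotational symmetry, so one of its faces has only boundedly many inequivalent starting corners. This proves the second claim.

A connected ribbon graph with $\nu$ edges and cycle rank $l$ can be encoded by a walk around a spanning tree, a matching of the $2l$ remaining half-edges, and $l$ twists. So there are at most $C^\nu\nu^l$ such graphs. A skeleton has at most $k$ components and at least $(2\nu-\mu)/3$ vertices, so its cycle rank is at most $(\nu+\mu)/3+k$. Hence there are at most $C^{\nu+1}\nu^{(\nu+\mu)/3}$ skeletons with given $\nu$ and $\mu$. Since $\nu\le2n_*\le\Lambda^2$, the sum of $\nu^{\mu/3}\Lambda^{-\mu}$ over $\mu$ is bounded. Finally, the strip lengths can be chosen in at most $(2n)^{\nu+\nu_0-1}/(\nu+\nu_0-1)!$ ways. Multiplying these bounds gives \eqref{eq:count}.
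\end{proof}

\begin{lem}\label{lem:spr}
Let $X(p)$ and $Y(p)$ be analytic on a fixed bounded domain, and let $\mathcal O$ be a fixed compact subset of it. Suppose that $X(p)/\rho_1$ and $Y(p)/\rho_2$ are admissible on the whole domain, where $\rho_1,\rho_2\in[\frac12,2]$. Put $Z=X\cV Y\cV^*$.
\begin{itemize}
\item[(i)] With probability at least $1-N^{-1}$, we have $\spr Z\le\rho_1\rho_2\,\ee^{CL/\Lambda}$ on $\mathcal O$.
\item[(ii)] If $\rho_1\rho_2\le1-c$ for a fixed $c>0$, then with probability $1-O(L^{-2})$ we also have $|\log\det(1-Z)|\le L$ on $\mathcal O$. Here $\log\det(1-Z)=-\sum_{r\geq1}\Tr Z^r/r$.
\end{itemize}
\end{lem}

\begin{proof}
Let $l=\lfloor\Lambda\rfloor$. Then $\|Z^l\|_{\HS}^2$ is a trace of the form \eqref{eq:words}, with two exceptional letters $X^*X$ and $YY^*$. These become admissible after division by $N^C$. So Lemma \ref{lem:count} gives $\E\|Z^l\|^2_{\HS}\le N^C(\rho_1\rho_2)^{2l}$. The function $\|Z(p)^l\|_{\HS}^2$ is subharmonic, so the same bound holds for the expected supremum over $\mathcal O$. Markov's inequality proves (i).

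For $r\le l$, Lemma \ref{lem:count} with $k=2$ gives $\E|\Tr Z^r|^2\le Cr(1-c)^{2r}$. By subharmonicity again, $\sup_{\mathcal O}|\sum_{r\le l}\Tr Z^r/r|$ has a bounded second moment. On the event in (i), the terms with $r>l$ sum to $o(1)$. This proves (ii).
\end{proof}

We will apply Lemma \ref{lem:spr} conditionally on $\mathcal F_j$, to $\wh X$ and $\wh Y$, and on domains that become fixed after rescaling the coordinates.

\section{Proof of Proposition \ref{prop:rg}}\label{sec:rg}

\subsection{Estimates at a given scale}
The event $\Xi_j$ controls only tracial quantities, together with the invertibility of $M_j$. We first show that this determines what we need to know about the matrix $X_j$.

Let $1\le j\le J$ and $s=s_j$, so that $s\le\theta$. On $\Xi_j$, the identity $\omega_j=\Omega(u_j,v_j)$ and \eqref{eq:ind} show that $\omega_j$ differs from \eqref{eq:exps} by an analytic function of size $O(\eps_js)$. By \eqref{eq:exp0} and Cauchy's estimates we obtain, for $p\in\cP(\alpha s)$ and $\alpha\le\delta/2$,
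\begin{equation}\label{eq:jac}
\begin{aligned}
\partial_x\omega_j&=(1-2bx/s)e+O(\alpha s+\eps_j),&\qquad s\,\partial_\eta\omega_j&=\mathrm{id}_{\cB_0}+O(s+\eps_j),\\
\partial_xu_j&=-g_*^{-1}fg_*^{-1}+O(\alpha s+\eps_j),&s\,\partial_\eta u_j&=O(s+\eps_j).
\end{aligned}
\end{equation}
In this subsection the implied constants may depend on $\delta$, but not on $\theta$.

\begin{lem}\label{lem:scale}
There is $K$ such that the following holds on $\Xi_j$, for $1\le j\le J$, $s=s_j$, $0<\alpha\le1/K$ and $p,p'\in\cP(\alpha s)$.
\begin{itemize}
\item[(i)] $\|X_j(p)\|\le K/s$ and $\|X_j(p)\|_2\le K$.
\item[(ii)] The operator $\wh\sT(p,p')\colon y\mapsto\tau(\wh X_j(p)y\wh X_j(p'))$ satisfies
\[
\|\wh\sT-\hat e\langle\hat e,\cdot\rangle\|\le K(\alpha+s+\eps_j),\qquad\Big|\langle\hat e,\wh\sT\hat e\rangle-1-\frac{b(x+x')}s\Big|\le K(\alpha^2+s^2+\eps_j).
\]
\item[(iii)] $\rho(\wh X_j(p))\le1+b\re x/s+K(\alpha^2+s^2+\eps_j)$.
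\item[(iv)] $m_J^{-3/2}\Tr(\wh X_J(p_*)\hat e)^3=(1+o(1))\Lambda^{-3/2}$ on $\Xi_J$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\omega^\circ=\omega_j(p_*)$ and $M^\circ=M_j(p_*)$. Both are Hermitian. Apply the inverse function theorem in the variables $(x/s,\eta/s^2,(z-E)/s^2)$, using \eqref{eq:jac}. It shows that the image of $\cP(\delta s)$ under $p\mapsto(z,\omega_j(p))$ contains the set
\[
|z-E|\le s^2/K,\qquad|\omega-\omega^\circ|\le s/K.
\]
On this set, $zP-Q_j-R_j\omega R_j^*$ is therefore invertible, and $g_j=h(u_j)+v_j=g_*+O(s)$.

Put $D=s^2P+sR_jR_j^*\ge0$, and
\[
\mathcal K=D^{1/2}(M^\circ)^{-1}D^{1/2},\qquad\mathcal J=R_j^*(M^\circ)^{-1}D^{1/2}.
\]
The matrix $M^\circ+tD$ corresponds to the point $(E+ts^2,\omega^\circ-ts)$, so it is invertible for $|t|\le1/K$. Since $\mathcal K$ is Hermitian, this gives $\|\mathcal K\|\le K$. Each of $sP^{1/2}$ and $s^{1/2}R_j$ equals $D^{1/2}$ times a contraction. Hence $\|\mathcal J\|\le Ks^{-1/2}$. By Cauchy's estimate,
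\[
\|\mathcal J\|_{\HS}^2=-\partial_t\Tr R_j^*(M^\circ+tD)^{-1}R_j\big|_{t=0}\le Km_js.
\]
The matrix $G_j(p_*)$ is $s^{-1/2}\mathcal J$ times a contraction, so it satisfies the two bounds in (i). For small $\alpha$ we can write $M_j(p)=M^\circ+D^{1/2}\Theta D^{1/2}$ with $\|\Theta\|\le1/(2K)$. Then
\[
G_j(p)=G_j(p_*)-\mathcal J\Theta(1+\mathcal K\Theta)^{-1}\mathcal J^*,
\]
and (i) follows.

(ii) Write $\sT_jy=\tau(X_j(p)yX_j(p))$. This operator is bounded by (i), and $g_j=g_*+O(\alpha s+\eps_j)$. Inserting \eqref{eq:jac} into the second identity of \eqref{eq:du}, we get
\[
\sT_je=\frac f{1-2bx/s}+O(\alpha s+\eps_j),\qquad\sT_j|_{\cB_0}=O(s+\eps_j).
\]
This is (ii) for $p=p'$. By (i) and Cauchy's estimate, $\|X_j(p)-X_j(p')\|_2=O(\alpha)$, which gives the first bound in general. The function
\[
\langle\hat e,\wh\sT(p,p')\hat e\rangle=m_j^{-1}\Tr\big(X_j(p)eX_j(p')e\big)
\]
is analytic, bounded and symmetric in $(p,p')$. It thus differs by $O(\alpha^2)$ from its value with both arguments at the midpoint. This gives the second bound.

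(iii) If $\|\mathsf A-\hat e\langle\hat e,\cdot\rangle\|\le\epsilon\le1/4$, then $\|\mathsf A\|\le|\langle\hat e,\mathsf A\hat e\rangle|+C\epsilon^2$, as one sees by writing $\mathsf A$ in block form. Apply this to $\wh\sT(p,p^\dagger)$ and use \eqref{eq:rho}.

(iv) Since $\tau X_J=0$,
\[
\partial_x\,m_J^{-1}\Tr(X_Je)^2=2m_J^{-1}\Tr\big(eX_Je\,G_J(\partial_x\omega_J)G_J\big).
\]
At $p_*$, the right side is $2m_J^{-1}\Tr(X_Je)^3+o(1/s_J)$, by (i) and \eqref{eq:jac}. The left side is $(2b+o(1))/s_J$, by Cauchy's estimate and (ii) with $\alpha=1/L$. It remains to note that $b/(s_J\sqrt{m_J})=\Lambda^{-3/2}$.
\end{proof}

We have $1/s_j\le C\sqrt{m_j}\,\Lambda^{-3/2}$ for $j\le J$, and $\tau X_j=0$. So $\wh X_j$ satisfies the last two conditions in \eqref{eq:adm}.

\subsection{Passing to the next scale}

\begin{proof}[Proof of Proposition \ref{prop:rg}]
The event $\Xi_0$ is certain when $\delta$ is small. Since $J=O(L)$, it suffices to show that $\mathbb P(\Xi_{j+1}\mid\mathcal F_j)=1-O(L^{-2})$ on $\Xi_j$. We drop the index $j$, and write $m',s',\omega'$ for $m_{j+1},s_{j+1},\omega_{j+1}$.

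\medskip\noindent\textbf{Step (i): Centering.}
On $\cP(4\delta s')$, put $g'=h(u)+v/\theta_j$. Then \eqref{eq:rec} reads $\omega'=u-g'^{-1}$. We have $M_{j+1}=zP-Q_j-R_j\cV_j\Sigma\cV_j^*R_j^*$, where
\[
\Sigma=\omega'\otimes\Pi_j+\sigma\otimes(1-\Pi_j).
\]
The choice of $g'$ gives $\tau(u-\Sigma)^{-1}=\theta_jg'+(1-\theta_j)h(u)=g$. So the matrix $Y$ of Lemma \ref{lem:ihara} satisfies $\tau Y=0$. By \eqref{eq:ind},
\begin{equation}\label{eq:contract}
|u-u_0|+|v/\theta_j-v_0/s'|\le\eps_js_j/\theta_j=\theta_j\eps_{j+1}s'.
\end{equation}

\medskip\noindent\textbf{Step (ii): The spectral radius.}
By \eqref{eq:exp0} and \eqref{eq:contract}, each of $|u-u_*|$, $|g-g_*|$ and $|g'-g_*|$ is at most $C\delta\theta+o(1)$. The same then holds for $\|Y-Y_*\otimes(1-\Pi_j)\|$. By \eqref{eq:rho1},
\[
\rho(\wh Y)\le\sqrt{1-\theta}+C\delta\theta+o(1).
\]
We also have
\[
\rho(\wh X)\le1+C\delta\theta+K\theta^2+o(1).
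\]
For $j\ge1$ this is Lemma \ref{lem:scale}(iii). For $j=0$ it follows from \eqref{eq:rho1} and $\|X_0(p)-X_*\|\le C|p|$. We choose $\delta$ with $C\delta\le1/16$, and then $\theta$ small. The product of the two bounds is then at most $1-\theta/4$.

Let $Z=X\cV_jY\cV_j^*$ and $\mathcal E=\log\det(1-Z)$. By Lemma \ref{lem:spr}, with conditional probability $1-O(L^{-2})$,
\[
\spr Z<1\quad\text{and}\quad|\mathcal E|\le L\qquad\text{on }\cP(2\delta s').
\]
We work on this event. By Lemma \ref{lem:ihara}, $M_{j+1}$ is invertible, statement (c) holds for $j+1$, and
\begin{equation}\label{eq:step}
\log\det M_{j+1}=\log\det M+m\log\det g+(m-m')\log\det(u-\sigma)+m'\log\det(u-\omega')+\mathcal E.
\end{equation}

\medskip\noindent\textbf{Step (iii): The new subordination data.}
Differentiate \eqref{eq:step} at fixed $z$. The left side gives $-m'\langle g_{j+1},\dd\omega'\rangle$. Since $g=(u-\omega)^{-1}$, the right side gives
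\[
-m\langle g,\dd\omega\rangle-m\langle g,\dd u-\dd\omega\rangle+(m-m')\langle h(u),\dd u\rangle+m'\langle g',\dd u-\dd\omega'\rangle+\dd\mathcal E.
\]
The terms with $\dd\omega$ cancel. Those with $\dd u$ cancel by Step (i). We are left with
\begin{equation}\label{eq:key}
m'\langle g'-g_{j+1},\dd\omega'\rangle=\dd\mathcal E.
\end{equation}
By \eqref{eq:exps} and \eqref{eq:contract}, the first line of \eqref{eq:jac} holds for $\omega'$ on $\cP(\delta s')$. So $(\partial_x\omega',s'\partial_\eta\omega')$ has a bounded inverse there. On the same domain, Cauchy's estimate bounds $\partial_x\mathcal E$ and $s'\partial_\eta\mathcal E$ by $KL/s'$. Hence \eqref{eq:key} yields
\[
|g_{j+1}-g'|\le\frac{KL}{m's'}=\frac KL\,\eps_{j+1}s'.
\]
The same bound follows for $|u_{j+1}-u|$ and $|v_{j+1}-v/\theta_j|$. Together with \eqref{eq:contract}, this proves \eqref{eq:ind} for $j+1$, because $\theta_j+K/L\le1$.

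Finally, let $\phi(y)=\log\det(y-\sigma)-\log\det(y-\omega')$ for $y\in\cB$ near $u$. By \eqref{eq:step},
\[
F_{j+1}-F_j=\mathcal E+m'\big(\phi(u_{j+1})-\phi(u)\big).
\]
The gradient of $\phi$ at $u$ is $h(u)-g'=-v/\theta_j=O(s')$, and its Hessian is bounded. So $|F_{j+1}-F_j|\le KL\le L^2$, which proves (b).
\end{proof}

\section{Proofs of Propositions \ref{prop:trace} and \ref{prop:mom}}\label{sec:last}

On the curve \eqref{eq:curve} we have $v_0=0$. So \eqref{eq:ind} gives, on $\Xi_j$,
\begin{equation}\label{eq:Y}
\|Y_j-Y_*\|\le C(|p|+\eps_js_j),\qquad\sqrt{m_j}\,|\tau Y_j|\le C\sqrt{m_j}\,|v_j|\le CL^2\Lambda^{-3/2}=o(\Lambda^{-1/2}).
\end{equation}
Thus $\wh Y_j$ also satisfies the last two conditions in \eqref{eq:adm}. At the last scale, $bx(\xi)/s_J=-(\xi/\Lambda)(1+O(|\xi|N^{-1/3}))$. By Lemma \ref{lem:scale}(iii), \eqref{eq:rho1} and \eqref{eq:Y},
\begin{equation}\label{eq:last}
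\rho(\wh X_J)\le\exp\Big(-\frac{\re\xi}\Lambda+O\Big(\frac{L^4}{\Lambda^2}\Big)\Big),\qquad\rho(\wh Y_J)\le1+O(s_J),\qquad|\xi|\le4L^2.
\end{equation}
The error terms stay $o(1)$ when multiplied by $\Lambda L^3$.

\subsection{Proof of Proposition \ref{prop:trace}}

\noindent\textbf{Step (i): The gap.}
Let $L^2\le\xi_0\le c_1N^{1/3}$. On the disc $|\xi-\xi_0|\le\xi_0/2$ we have $|p(\xi)|<\varrho:=C\xi_0N^{-1/3}$ and $\re x(\xi)\le-c\varrho$. Fix a small $\alpha_0$ that does not depend on $\theta$. Let $j\le J$ be the largest index with $\alpha:=\varrho/s_j\le\alpha_0$. If $c_1$ is small, then $j\ge1$. By Lemma \ref{lem:scale}(iii) and \eqref{eq:Y}, on $\Xi_j$ we can apply Lemma \ref{lem:spr} on this disc with
\[
\rho_1\rho_2\le1-c\alpha+K(\alpha^2+s_j^2+\eps_j).
\]
If $j<J$, then $\alpha\ge\alpha_0\theta/2$ and $s_j\le\theta$. If $j=J$, then $\alpha\ge cL^2/\Lambda$. In both cases $\rho_1\rho_2\le1-c\alpha/2$ and $\alpha\gg L/\Lambda$, provided that $\theta$ is small enough.

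Hence, outside an event of probability $N^{-1}$, we have $\spr Z_j<1$ for $|\xi-\xi_0|\le\xi_0/4$. By \eqref{eq:zeta}, $\cL(z(\xi))$ is invertible there. A union bound over $O(L)$ discs shows that there is no eigenvalue in $[z(L^2),E+c]$. If the edge is definite, statement (c) and Lemma \ref{lem:ihara} give $\cL(z(L^2))>0$. As $P\ge0$, there is then no eigenvalue above $z(L^2)$.

\medskip\noindent\textbf{Step (ii): The trace formula.}
The image of $\Gamma$ under $\xi\mapsto\xi^2$ crosses the real line only at $L^4$, and its endpoints are $(-3\pm4\ii)L^4$. Extend it by two horizontal rays to $-\infty$. There are $O(N)$ eigenvalues, so the residue theorem gives
\begin{equation}\label{eq:residue}
\sum_i\ee^{t\hat\lambda_i}=\frac1{2\pi\ii}\int_\Gamma\ee^{t\xi^2}\,\partial_\xi\log\det\cL(z(\xi))\,\dd\xi+O(N\ee^{-3tL^4}).
\end{equation}
We insert \eqref{eq:zeta} with $j=J$, and treat the two factors in turn.

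A direct computation gives $\dd F_0=\Tr(PM_0^{-1})\dd z-N\langle v_0,\dd u_0\rangle$. On the curve the second term vanishes, and $\Tr(PM_0^{-1})=\Tr(PM_*^{-1})+Nax+O(N|x|^2)$. By (b) and Cauchy's estimate on a disc of radius comparable to $\Lambda$, we have $\partial_\xi(F_J-F_0)=O(L^3/\Lambda)$ for $|\xi|\le4L^2$. So, by \eqref{eq:curve},
\[
\partial_\xi F_J=c_N\xi-2\xi^2+o(1),\qquad|\xi|\le4L^2,
\]
with a constant $c_N=O(N^{1/3})$. Deform $\Gamma$ to the imaginary axis, keeping its endpoints. The two horizontal pieces are negligible, and the odd term integrates to zero. Hence the contribution of $F_J$ to \eqref{eq:residue} is
\[
\frac1\pi\int_{\mathbb R}y^2\ee^{-ty^2}\dd y+o(1)=\frac1{2\sqrt\pi\,t^{3/2}}+o(1).
\]

By \eqref{eq:last} and Lemma \ref{lem:spr}(i), with probability $1-o(1)$ we have $\spr Z_J\le\exp(-L^2/(4\Lambda))$ within distance $L^2/4$ of $\Gamma$. There we expand $\log\det(1-Z_J)=-\sum_r\Tr Z_J^r/r$. The terms with $r>\Lambda L^3$ sum to $O(N^C\ee^{-L^5/4})$, and so do their derivatives on $\Gamma$. Since $|\ee^{t\xi^2}|\le\ee^{tL^4}$ on $\Gamma$, they are negligible. What remains is $S_t$. \qed

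\subsection{Proof of Proposition \ref{prop:mom}}
We condition on $\mathcal F_J$, assume $\Xi_J$, and drop the index $J$. It suffices to treat the sum over $r$ in \eqref{eq:St}. We expand a product of $k$ such sums in diagrams, where the letters of the $i$-th face are $\wh X(\xi_i)$ and $\wh Y(\xi_i)$.

\medskip\noindent\textbf{Step (i): Domination.}
We have $r^{-1}\partial_\xi\Tr Z^r=\Tr(Z'Z^{r-1})$, which is a sum of two traces with one differentiated letter each. By Cauchy's estimate, $\Lambda\partial_\xi\wh X$ and $\Lambda\partial_\xi\wh Y$ are bounded multiples of admissible letters. Put $y=r/\Lambda\le L^3$. By \eqref{eq:last}, each of the two traces is
\[
O(\Lambda^{-1}\ee^{-y\re\xi})
\]
times a trace of admissible letters.

For the term with index $r$, deform $\Gamma$ to the line $\re\xi=y^{2/3}\le L^2$, joined to the endpoints of $\Gamma$ by horizontal segments. On the new contour,
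\[
\int|\ee^{t\xi^2}|\,\ee^{-y\re\xi}\,|\dd\xi|\le C\ee^{-y^{5/3}/2}.
\]
By Lemma \ref{lem:count}, a diagram therefore contributes at most
\begin{equation}\label{eq:dom}
C^{\nu+1}\Lambda^{-\nu-\mu-k}\exp\big(-c(n/\Lambda)^{5/3}\big).
\end{equation}
Note that $n\le k\Lambda L^3\le n_*$. Since $5/3>3/2$, it follows from \eqref{eq:count} that the contributions are summable over $\nu$, uniformly in $N$. We may thus fix the skeleton, together with the marks of its vertices.

By the second claim of Lemma \ref{lem:count}, the sum over the $\nu+\nu_0$ strip lengths is dominated by a Riemann sum of mesh $1/\Lambda$ of a bounded, rapidly decaying function. So we may assume that all strip lengths are of order $\Lambda$, and that the $\xi_i$ are bounded.

If $\mu>0$, the skeleton contributes $o(1)$ by \eqref{eq:dom}. The same is true if it has a vertex of degree one, by \eqref{eq:Y} and $\tau X=0$. It is also true if it has a $Y$-vertex of degree three, since such a vertex has size $O(m^{-1/2})=o(\Lambda^{-3/2})$. As $W$-vertices have even degree, only the skeletons whose vertices are all $X$-vertices of degree three remain.

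\medskip\noindent\textbf{Step (ii): Universal weights.}
Along a strip between the faces $i$ and $i'$, the marks repeat the pattern $X,W,Y,W$. The $W$-vertices act as identities. Up to $O(s_J)$, each $Y$-vertex acts as a self-adjoint contraction that fixes $\hat e$. For $\beta=1$, the letters are symmetric matrices, and transposition is an isometry of $\cB$ that fixes $\hat e$. So, by Lemma \ref{lem:scale}(ii), one period of the strip acts as an operator $\mathsf A$ with
\[
\mathsf A=\hat e\langle\hat e,\cdot\rangle+O(\Lambda^{-1}),\qquad\langle\hat e,\mathsf A\hat e\rangle=1-\frac{\xi_i+\xi_{i'}}\Lambda+O(\Lambda^{-2}).
\]
A product of $l$ such operators, with $1\le l=O(\Lambda)$, equals $\ee^{-l(\xi_i+\xi_{i'})/\Lambda}\big(\hat e\langle\hat e,\cdot\rangle+o(1)\big)$.

Each trivalent vertex is thus evaluated at $(\hat e,\hat e,\hat e)$. By Lemma \ref{lem:scale}(iv), its value is $(1+o(1))\Lambda^{-3/2}$; the dependence on the $\xi_i$ is negligible by Lemma \ref{lem:scale}(i) and Cauchy's estimate. There are $2\nu/3$ such vertices. We conclude that
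\[
w(\mathfrak d)=(1+o(1))\,\Lambda^{-\nu}\prod_{i=1}^k\ee^{-r_i\xi_i/\Lambda},
\]
locally uniformly in $(\xi_1,\dots,\xi_k)\in\C^k$. We may therefore differentiate this formula and integrate it as in \eqref{eq:St}. Up to $o(1)$, the contribution of the skeleton is
\begin{equation}\label{eq:limit}
\sum_{\mathfrak d}\Lambda^{-\nu-k}\prod_{i=1}^k\frac1{2\sqrt{\pi t_i}}\exp\Big(-\frac{r_i^2}{4t_i\Lambda^2}\Big),
\end{equation}
where the sum is over the diagrams with this skeleton.

The sum over these diagrams is a sum over the strip lengths and over the starting corners of the faces, divided by the number of symmetries. The starting corners give the factor $r_1\cdots r_k$, with one $r_i$ omitted for each bare cycle, up to a constant that depends only on the skeleton and on $\beta$. So \eqref{eq:limit} is a Riemann sum in $\nu+\nu_0$ variables, and it converges as $\Lambda\to\infty$. It does not otherwise involve the pencil or the designs. Summing the limits over the skeletons defines $\mathfrak m_\beta$. \qed

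\begin{rem}
As a check on the normalizations, take $\beta=2$ and $k=1$. The only trivalent skeleton of genus one contributes $t^{3/2}/(24\sqrt\pi)$. This agrees with the known formula $\E\sum_i\ee^{t\mathfrak a_i}=\ee^{t^3/12}/(2\sqrt\pi\,t^{3/2})$.
\end{rem}

\appendix
\section{Regularity of the edge for free sums}\label{sec:sum}

The verifications in this appendix are deterministic and do not use Theorem \ref{thm:main}.

Suppose that all $q_i=1$. Then $\cB$ is commutative, and $h(u)_\iota^{-1}=u_\iota-1/u_{\iota'}$. Hence
\[
v=g\,h(u)\,(\omega-\chi),\qquad\text{where }\chi_\iota=1/u_{\iota'}.
\]
At a solution of $\omega=\chi$, \eqref{eq:dv} gives $\sS\sT=\partial_\omega\chi$. Suppose that the bounds in Assumption \ref{ass:reg}(i) hold, with $M_*>0$ and $u_*-\sigma>0$. Suppose also that $\partial_\omega\chi$ fixes a vector $e$ with entries in $[c,C]$, and that its entries of size at least $c$ form an irreducible pattern. We claim that Assumption \ref{ass:reg}(ii) and the bound $b\ge c$ follow.

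Indeed, $Y_*$ consists of $2\times2$ blocks with zero diagonal, so $\sS$ exchanges $\iota$ and $\iota'$ with bounded weights. Then $\sS f=e$ gives $f\ge c$, and we can normalize $\langle e,f\rangle=1$. By the Perron--Frobenius theorem and compactness, $1-\sS\sT$ has a uniformly bounded inverse on $\cB_0$. When $M>0$, the Cauchy--Schwarz inequality shows that each $1/g_\iota$ is concave in $\omega$, and so is each $u_\iota$. Therefore
\[
b=\tfrac12\langle f,\partial_\omega^2\chi[e,e]\rangle\ge\sum_\iota f_\iota\frac{(\partial_\omega\chi_\iota[e])^2}{\chi_\iota}=\sum_\iota\frac{f_\iota e_\iota^2}{\chi_\iota}\ge c.
\]

\begin{proof}[Proof of Corollary \ref{cor:sum}]
After adding constants we may assume that $B_i\ge1$ for $i\ge1$. Take the pencil
\[
\cL(z)=\begin{pmatrix}z-B_0&-U_1&\cdots&-U_d\\-U_1^*&B_1^{-1}&&\\ \vdots&&\ddots&\\-U_d^*&&&B_d^{-1}\end{pmatrix},\qquad
M=\Big(z-\sum_{i=1}^d\omega_i-B_0\Big)\oplus\bigoplus_{i=1}^d(B_i^{-1}-\omega_{i'}).
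\]
In this proof the subscripts of $\omega,g,u$ are labels. By Schur's formula, the eigenvalues of $\cL$ are those of $B_0+\sum_iU_iB_iU_i^*$. Consider the curve
\[
z=\mathsf z(y),\qquad\omega_i=w_i(y)-1/y,\qquad\omega_{i'}=1/w_i(y).
\]
Along it, $g_i=y$ and $g_{i'}=w_i(w_iy-1)$. Hence $u_i=w_i$ and $u_{i'}=1/\omega_i$, so that $\omega=\chi$. Jensen's inequality gives $\omega_i\ge\tr B_i\ge1$. At $y_*$ we have $M\ge c$ and $u_iu_{i'}\ge1+c$, which gives Assumption \ref{ass:reg}(i) and definiteness.

Since $\mathsf z'(y_*)=0$, the vector $\dd\omega/\dd y$ is fixed by $\partial_\omega\chi$ at $y_*$. Its entries are
\[
\frac1{y^2}-\frac1{\tr(w_i-B_i)^{-2}}\qquad\text{and}\qquad\frac1{w_i^2\tr(w_i-B_i)^{-2}},
\]
and they lie in $[c,C]$ by the lower bound on the variances. As $\chi_i$ depends only on $\omega_{i'}$, it follows that $\partial\chi_i/\partial\omega_{i'}\ge c$. For all $i,l\ge1$ we also have
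\[
\frac{\partial\chi_{i'}}{\partial\omega_l}=\frac1{w_i^2}\Big(\frac{\tr(w_0-B_0)^{-2}}{y^2}-\mathbf 1_{i=l}\Big)\ge c.
\]
These entries form an irreducible pattern. Finally, $a=\tr(w_0-B_0)^{-2}\sum_{i=1}^de_i\ge c$. So Assumption \ref{ass:reg} holds, with a definite edge.

Along the curve, $y=N^{-1}\Tr(PM^{-1})=y_*+ax+O(x^2)$ and $z-E=bx^2/a+O(x^3)$. Hence $\mathsf z''(y_*)/2=b/a^3=\gamma^{-3}$. The corollary now follows from Theorem \ref{thm:main}.
\end{proof}

\paragraph{The setting of \cite{JP}.}
Here $d=1$. The spectral measures of $A$ and $B$ are within L\'evy distance $N^{-1+\epsilon}$ of fixed laws $\mu_\alpha$ and $\mu_\beta$, their supports are bounded, and there are no upper outliers. Define $\mathsf z_\infty$ from the limiting laws, as in Corollary \ref{cor:sum}, and let $F_\alpha,F_\beta$ be their reciprocal Cauchy transforms.

By \cite[Lemma 3.3]{JP}, the subordination points at the upper edge $E_+$ of $\mu_\alpha\boxplus\mu_\beta$ lie strictly to the right of the two supports, and they satisfy $(F_\alpha'-1)(F_\beta'-1)=1$. Equivalently, $1/F_\alpha'+1/F_\beta'=1$, which says that $\mathsf z_\infty$ has a critical point with value $E_+$. This critical point is nondegenerate, because $F_\alpha'',F_\beta''<0$ there. On a complex neighborhood of it, $\mathsf z-\mathsf z_\infty=O(N^{-1+\epsilon})$. So the hypotheses of Corollary \ref{cor:sum} hold, $E=E_++O(N^{-1+\epsilon})$, and $\gamma$ converges. This covers two semicircle laws of variance $1/2$, for which $\mathsf z_\infty(y)=y+1/y$, as used in Section \ref{sec:proof}.

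\paragraph{Sums of unitaries.}
For $\sum_i(U_i+U_i^*)$ with $d\ge2$, take $P=I$, $Q=0$ and $R=(I,\dots,I)$. Then
\[
M=z-\sum_\iota\omega_\iota,\qquad u_\iota=z-\sum_{\jmath\ne\iota}\omega_\jmath.
\]
At $E=2\sqrt{2d-1}$ and $\omega_\iota=(2d-1)^{-1/2}$, we have $M>0$, $u_\iota=\sqrt{2d-1}>1$ and $\omega=\chi$. The matrix $\partial\chi_\iota/\partial\omega_\jmath=\mathbf 1_{\jmath\ne\iota'}/(2d-1)$ is irreducible and fixes the constant vector. Also $a>0$. So this is a definite regular edge.

\end{document}
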